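\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}

\title[A Furstenberg type estimate in $\R^n$]{A Furstenberg type estimate in $\R^n$ that is sharp to first order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $\alpha$-Furstenberg set in $\R^n$ is conjectured to have Hausdorff dimension at least $\frac{n-1}2+\frac{n+1}2\alpha$. We prove this in every dimension up to an error $o(\alpha)$ as $\alpha\to0$, and so obtain the conjectured coefficient of $\alpha$. No spacing, stickiness or regularity condition is assumed.
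\end{abstract}
\maketitle

\section{Introduction}

\subsection{Furstenberg sets in $\R^n$}
Let $0<\alpha\le1$. A set $E\subset\R^n$ is an $\alpha$-Furstenberg set if every direction is the direction of a line $\ell$ with $\dim_{\rm H}(E\cap\ell)\ge\alpha$. In the plane, Wolff \cite{Wo} conjectured that $\dim_{\rm H}E\ge\frac12+\frac32\alpha$. Fu, Gan and Ren \cite{FGR} proved the discretized statement when the points on each line are evenly spaced. Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS}, proved it in general. Zhang \cite{Z1} conjectured a positive answer to the corresponding question in all dimensions.

\begin{question}\label{q}
Does every $\alpha$-Furstenberg set $E\subset\R^n$ satisfy
$\dim_{\rm H}E\ge\frac{n-1}2+\frac{n+1}2\alpha$?
\end{question}

The case $\alpha=1$ is the Kakeya conjecture. The analogue of Question \ref{q} is known for finite configurations in $\R^n$ \cite{Z2}, and over prime fields in dimensions two and three \cite{Le,PSTX}. In $\R^n$ there are two basic estimates. The Kakeya maximal estimate, which follows from OpenAI's recent proof of the local smoothing conjecture (see \cite{XW,HLS}), gives $\dim_{\rm H}E\ge n\alpha$. The fact that two points determine a line gives $\dim_{\rm H}E\ge\frac{n-1}2+\alpha$ (see \cite{Her}), which is better for $\alpha<\frac12$. The second bound has the right value at $\alpha=0$, but its slope is $1$ instead of $\frac{n+1}2$. Our main result gives the conjectured slope.

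\begin{theorem}\label{main}
For every $n\ge2$ and $\eta>0$ there is $\alpha_0>0$ such that, for $0<\alpha\le\alpha_0$, every $\alpha$-Furstenberg set $E\subset\R^n$ satisfies
\[
\dim_{\rm H}E\ge\frac{n-1}2+\Big(\frac{n+1}2-\eta\Big)\alpha .
\]
\end{theorem}

\begin{remark}
Theorem \ref{main} does not answer Question \ref{q} for any fixed $\alpha$. The proof uses compactness and gives no explicit $\alpha_0$. It uses neither the planar theorem nor a Kakeya estimate.
\end{remark}

\subsection{The estimate for tubes}
Theorem \ref{main} comes from a discretized estimate.

\begin{theorem}\label{tubes}
For every $n\ge2$ and $\eta>0$ there is $\alpha_0>0$ with the following property. For $0<\alpha\le\alpha_0$ there is $\e>0$ such that the following holds for small $\de$. Let $\T$ be a set of at least $\de^{\e-(n-1)}$ many $\de$-tubes in the unit ball of $\R^n$, with $\de$-separated directions. For $T\in\T$, let $Y(T)$ be a nonempty set of lattice $\de$-balls meeting $T$, of which at most $\de^{-\e}r^\alpha|Y(T)|$ lie in any ball of radius $r\ge\de$. Then $\B=\bigcup_TY(T)$ satisfies
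\[
|\B|\ge\de^{-\frac{n-1}2-(\frac{n+1}2-\eta)\alpha}.
\]
\end{theorem}

Here is the idea. Suppose that the lines through a typical point spread along a subspace $F$ at angle $2^{-\theta}$, and that $Y(T)$ branches at scale $2^{-y}$. Then $\B$ is locally uniform along $F$ at scale $2^{-\theta-y}$ (Proposition \ref{sum}). Scales therefore add, and a density theorem for sums of sets of integers gains $\alpha$ in each of the $n-1$ transverse directions. For this we need coordinates in which every direction is both occupied at a coarse scale and empty at a fine scale. If $Y(T)$ branches at many scales, we find such coordinates by minimizing an entropy. If it branches at few scales, we show that the tubes cluster in full convex sets and count directly.

Several ingredients have earlier sources. Describing a measure by the subspaces along which it is uniform at each scale goes back to Hochman \cite{Ho}. Sharp consequences of branching at almost all scales were recently proved in \cite{OS2,CSWZ}. Our boxes in the space of point--line pairs are like those of \cite{CPZ}, and grouping tubes into convex sets is central in \cite{WZ}. Lemma \ref{mann} is a version of the density theorems of Besicovitch and Mann \cite{Be,Ma}, and Lemma \ref{local} follows an argument of Bourgain \cite{Bo}.

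\medskip
Section \ref{ex} contains the sharp example. Section \ref{ent} reduces both theorems to an entropy inequality. Sections \ref{scales} and \ref{small} develop the two tools, and Section \ref{proof} proves the inequality.

\medskip\noindent{\bf Notation.}
We put $d=n-1$ and $\de=2^{-L}$. Logarithms, entropy $H$ and mutual information $I$ are in base $2$. For a vector $u$, $u_r$ is the corner of the dyadic cube of side $2^{-r}$ containing $u$. We call $r$ a level, and round levels when necessary. $B(\rho)$ is the ball of radius $\rho$ about $0$ in $\R^d$. For symmetric matrices, $\preceq$ is the positive semidefinite order, $\mathbf 1$ is the identity, $X_+$ is the positive part, and $\|X\|=2\tr X_+-\tr X$ is the trace norm.

\section{Sharp example}\label{ex}
This is the construction of Wolff and Zhang \cite{Wo,Z1}. Let $Q$ be a small multiple of $\de^{-1/2}$. For $a,b\in\{1,\dots,Q\}^d$, take the line
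\[
x=(1-t)a/Q+\sqrt2\,t\,b/Q
\]
in $\R\times\R^d$. Since $\sqrt2$ is badly approximable, these $\sim\de^{-d}$ lines have $\de$-separated directions. On each line, use those $t$ for which $\sqrt2t/(1-t)$ is a reduced fraction $p/q$ with $p,q\sim\de^{-\alpha/2}$. There are $\sim\de^{-\alpha}$ such $t$, and they are $\gtrsim\de^\alpha$-separated. For each of them, $x=(1-t)(qa+pb)/(qQ)$ takes $\lesssim\de^{-d(1+\alpha)/2}$ values. Thus $|\B|\lesssim\de^{-\frac{n-1}2-\frac{n+1}2\alpha}$, and the coefficient $\frac{n+1}2$ in Theorem \ref{tubes} cannot be increased.

\section{Entropy formulation}\label{ent}

\subsection{Configurations}
We write a line as $\ell=(\ell(0),v)\in\R^{2d}$, with $\ell(t)=\ell(0)+tv$. We let $L\to\infty$ along a sequence, and pass to subsequences freely. Let $W=\lfloor\log\log L\rfloor$; we may assume that $W$ divides $L$.

\begin{definition}
An $\alpha$-\emph{configuration} consists, for each $L$, of a bounded random line $\ell$ and a random $t\in[0,1)\cap\de\Z$ with the following properties.
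\begin{itemize}
\item[(C1)] $v_L$ determines $\ell$, and is uniform on a set of $2^{dL-o(L)}$ points.
\item[(C2)] Given $\ell$ and $t_{jW}$, the variable $t_{(j+1)W}$ is uniform on a set of $2^{\beta_j}$ points, where $\beta_j$ is not random. Moreover $\sum_{jW<uL}\beta_j=\beta(u)L+o(L)$, for a function $\beta$ with $\beta(u)\ge\alpha u$ on $[0,1]$.
\end{itemize}
\end{definition}

The function $\beta$ is nondecreasing and $1$-Lipschitz. Let $\Sigma=L\cdot\operatorname{supp}d\beta$ be the set of \emph{branching levels}. It contains $0$. Let $p=(t,\ell(t)_L)$ be the random point. The \emph{gain} of $X$ given $S$ is
\[
\gamma(X|S)=H(X|S)-2H(X|S,p)=I(X;p|S)-H(X|S,p).
\]
It obeys the chain rule. We write
\[
h[a,b]=H(\ell_b|\ell_a),\qquad\gamma[a,b]=\gamma(\ell_b|\ell_a),\qquad\gamma=\gamma[0,L].
\]

\begin{prop}\label{gain}
For every $\eta>0$ there is $\alpha_0>0$ such that every $\alpha$-configuration with $\alpha\le\alpha_0$ has $\gamma\ge(1-\eta)d\alpha L-o(L)$.
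\end{prop}

\subsection{Relations between the statements}

\begin{proof}[Proposition \ref{gain} implies Theorem \ref{tubes}]
Fix $\alpha$, and take counterexamples with $\e,\de\to0$. After keeping a fixed fraction of the tubes and applying a similarity, their axes are graphs over $t\in[0,1)$ with bounded slopes and distinct $v_L$. Pigeonhole the branching numbers of each $Y(T)$ at the levels $jW$, from fine to coarse. Then pigeonhole the tubes, so that these numbers do not depend on $T$. Each step loses a factor $O(W)^{L/W}=2^{o(L)}$. A uniformly chosen tube and ball now give an $\alpha$-configuration, and
\[
\log|\B|+O(1)\ge H(p)=I(\ell;p)+H(t|\ell)\ge\tfrac12(dL+\gamma)+\alpha L-o(L).
\]
Proposition \ref{gain}, with $\eta/d$ in place of $\eta$, gives a contradiction.
\end{proof}

\begin{proof}[Theorem \ref{tubes} implies Theorem \ref{main}]
Let $s<\alpha$. After rescaling, for a set of directions of positive outer measure, $E\cap\ell$ has $s$-dimensional Hausdorff content $\gtrsim1$ inside the ball of radius $\frac14$. Cover $E$ by small dyadic cubes. There is a large $L$ such that, for a set of directions of outer measure $\gtrsim L^{-2}$, the cubes of side $\de=2^{-L}$ cover a part of $\ell$ of content $\gtrsim L^{-2}$. Choose $\gtrsim L^{-2}\de^{-d}$ such directions that are $\de$-separated. The discrete Frostman lemma \cite{FO} gives sets $Y(T)$ as in Theorem \ref{tubes}, with exponent $s$. Hence the cover contains $\gtrsim\de^{-\frac{n-1}2-(\frac{n+1}2-\eta)s}$ cubes of side $\de$. Let $s\to\alpha$.
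\end{proof}

\subsection{Two points determine a line}
A variable $S$ is \emph{admissible} if $I(S;t|\ell)=o(L)$. For admissible $S$ and $y<y'$, we have in probability
\begin{equation}\label{frost}
-\log\PP(t_{y'}|t_y,\ell,S)=\big(\beta(y'/L)-\beta(y/L)\big)L+o(L).
\end{equation}
Indeed, the left side has this mean, and by (C2) it rarely exceeds it by more than $o(L)$. Call $y$ \emph{active} if $\beta(y/L+u)>\beta(y/L)$ for all $u>0$. The active levels are dense in $\Sigma$ and include $0$. By \eqref{frost}, if $y$ is active and $t,t'$ are independent copies given $t_y$ and some function of $(\ell,S,t_y)$, then
\begin{equation}\label{sep}
|t-t'|\ge2^{-y-o(L)}\quad\text{with probability }1-o(1).
\end{equation}

For a centered ellipsoid $\Om\subset\R^d$, tile $\R^d$ by boxes comparable to $\Om$, and let $\ell_\Om$ be the pair of boxes containing $\ell(0)$ and $v$. Sums and intersections of ellipsoids are replaced by comparable ellipsoids. We say that $S$ \emph{localizes $\ell$ to $\Om$} if $S$ determines $\Om$, and determines $\ell(0)$ and $v$ up to errors in $O(1)\Om$. If also $\Om\supset B(\de)$, then (C1) gives
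\begin{equation}\label{wolff}
H(S)\ge\E\log(1/|\Om|)-o(L).
\end{equation}
In particular $h[0,r]\ge dr-o(L)$, with equality for $r=L$.

\begin{lemma}\label{two}
Let $S$ be admissible and localize $\ell$ to $\Om$. Let $\Om'$ be determined by $S$, with $B(\de)\subset\Om'\subset\Om$. Then $\gamma(\ell_{\Om'}|S)\ge-o(L)$. Moreover, for $y\in\Sigma$, $\Om_1=2^{-y}\Om+\Om'$ and $\Om_2=\Om\cap2^y\Om'$,
\begin{equation}\label{drop}
\gamma(\ell_{\Om'}|S)\ge\tfrac12H(\ell_{\Om_1}|S)-\tfrac12H(\ell_{\Om'}|\ell_{\Om_2},S)-o(L).
\end{equation}
\end{lemma}

\begin{proof}
We condition on $S$, omit errors $o(L)$, and write $\ell'=\ell_{\Om'}$. Let $q$ be a copy of $p$, independent of $p$ given $\ell'$. By \eqref{sep}, $p$ and $q$ determine $\ell'$ up to $o(L)$ bits. So $H(\ell'|p)\le I(\ell';q|p)\le I(\ell';q)$, which is the first claim.

By continuity we may assume that $y>0$ is active. The coarse point $p_1=(t_y,\ell(t_y)_{\Om_1})$ is determined by $p$ up to $O(1)$ bits. The argument just given shows that
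\begin{equation}\label{ends}
I(\ell';p_1)\ge\tfrac12H(\ell_{\Om_1}),\qquad H(\ell'|\ell_{\Om_2},p)\le\tfrac12H(\ell'|\ell_{\Om_2}).
\end{equation}
Now take $q$ independent of $p$ given $(\ell',p_1)$. Then $p$ and $q$ determine $\ell_{\Om_2}$, so $H(\ell_{\Om_2}|p)\le I(\ell';q|p)\le I(\ell';p|p_1)$. Finally,
\begin{equation}\label{split}
\gamma(\ell')=\big[I(\ell';p|p_1)-H(\ell_{\Om_2}|p)\big]+I(\ell';p_1)-H(\ell'|\ell_{\Om_2},p),
\end{equation}
and \eqref{drop} follows.
\end{proof}

By the first claim and the chain rule, the gain between two intermediate ellipsoids is at most the total gain plus $o(L)$. For balls, \eqref{drop} says that $h[r,r+y]\le h[r',r'+y]+2\gamma+o(L)$ when $r\le r'$. Taking $r=0$, and then $r'=L-y$, we get
\begin{equation}\label{flat}
h[r,r+y]=dy+O(\gamma)+o(L)\qquad(y\in\Sigma,\ 0\le r\le L-y).
\end{equation}

We will also magnify segments. For an active $y$, condition on $t_y$ and put $\ell^*=(2^y\ell(t_y),v)$ and $t^*=2^y(t-t_y)$. This \emph{segment configuration} has levels up to $L-y$, and satisfies (C2) with $\beta(y/L+\cdot)-\beta(y/L)$ in place of $\beta$, apart from the lower bound. Lemma \ref{two} applies to it. Its total gain $\gamma^*$ is at most the bracket in \eqref{split} for $\Om=B(1)$ and $\Om'=B(\de)$. So \eqref{ends} and \eqref{wolff} give
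\begin{equation}\label{seg}
\gamma^*\le\gamma+o(L),\qquad h^*[a,b]=h[a,b]+O(y+1).
\end{equation}

\section{Adding scales}\label{scales}

\subsection{Gaussian noise}
Let $G$ be a standard Gaussian vector independent of everything else. For a random vector $X$ and a variable $O$, put
\[
M(r)=\E\Cov(G\,|\,O,X+2^{-r}G).
\]
Then $0\preceq M\preceq\mathbf 1$, and $M$ decreases when $O$ is enlarged. We have $\mathbf 1-M=\E\zeta\zeta^T$, where $\zeta=\E[G|O,X+2^{-r}G]$ is $-2^{-r}$ times the logarithmic gradient of the conditional density of $X+2^{-r}G$. Also
\begin{equation}\label{mmse}
\begin{gathered}
I(X;X+2^{-r}G|O)=H(X_r|O)+O(1),\\
\frac d{dr}I(X;X+2^{-r}G|O)=\tr M(r).
\end{gathered}
\end{equation}
The second formula is de Bruijn's identity in the form of \cite{GSV}. If the noise is decreased only in a unit direction $e$, the derivative is $\langle Me,e\rangle$. Finally, changing $X$ by at most $2^{-r}\rho$ changes $M(r)$ by $O(\rho^{1/4})$, because shifting $G$ by $\rho$ changes its law by $O(\rho)$ in total variation.

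\subsection{The matrix inequality}
Let $S$ be admissible and localize $\ell$ to $B(2^{-a})$. We allow linear coordinates on $\R^d$ that depend on $S$, provided that in these coordinates $p=(t,x)$ satisfies $|x-\ell(t)|\lesssim2^{-b}$. We translate the dyadic grids in $\R^d$ at random, and include the translations in $S$. The index $i$ runs over the windows $[iW,(i+1)W]\subset[a,b]$. Define
\[
P(r)=\E\big[\Cov(G\,|\,S,p,v+2^{-r}G)\,\big|\,S\big],
\]
and let $P_i$ be its average over window $i$. By \eqref{mmse},
\begin{equation}\label{trP}
\E\int_a^r\tr P=H(\ell_r|S,p)+O(1)\qquad(a\le r\le b).
\end{equation}
Let $F_i$ be the span of the eigenvectors of $\Cov(2^{iW}v\,|\,S,p,v_{iW})$ with eigenvalue at least $2^{-3W}$. Let $\Pi_i$ be the orthogonal projection onto $F_i$. In matrix inequalities, $o(1)$ denotes a matrix whose expected norm tends to $0$.

\begin{prop}\label{sum}
{\rm(a)} We have $P_i\preceq\E[\Pi_i|S]+o(1)$. This remains true, with the same subspaces $F_i$, if $S$ is enlarged and the coordinates are changed by a matrix that depends on $S$ and is bounded together with its inverse.

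{\rm(b)} There are matrices $Q_i\succeq0$, determined by $S$, with
\[
W\sum_i\E\tr Q_i\le I(\ell_b;p|S)+O(1)
\]
and with the following property. Fix $\e>0$ and $\kappa\in\{6,7\}$. For all but $o((L/W)^2)$ of the pairs $(i,j)$ for which $\beta_j\ge\e W$ and both sides are defined,
\[
\E[\Pi_i|S]\preceq Q_{i+j-\kappa}+o(1).
\]
\end{prop}

\begin{proof}
(a) Let $\theta=iW$ and $\theta+\sqrt W\le r\le\theta+W$. Since the grid is random, $v+2^{-r}G$ determines $v_\theta$ with probability $1-o(1)$. Given $(S,p,v_\theta)$, the component of $v$ orthogonal to $F_i$ has standard deviation $O(2^{-\theta-3W/2})=o(2^{-r})$. Hence we can estimate $G$ with an error equal to $\Pi_iG+o(1)$ in $L^2$. Since $G$ is independent of $(S,\Pi_i)$, both assertions follow.

(b) We condition on $S$ throughout and replace $\ell$ by $\ell_b$. Put $k=100W$ and $k'=W\lceil\log L\rceil$.

\emph{Step 1: Construction of $Q$.} For $y\in W\Z\cap[0,L]$ let
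\begin{gather*}
O(y,r)=\big(t_y,\ v_{\lfloor r\rfloor-y+k'},\ \ell(t_y)+2^{-r}G\big),\qquad M(y,r)=\E\Cov(G|O(y,r)),\\
\Lambda(y,r)=M(y,r)-\E\Cov(G|O(y,r),t_{y+W})\succeq0 .
\end{gather*}
From $O(y,r)$ and $t_{y+W}$ we can compute $O(y+W,r)$, with an error $O(2^{-r-k'})$ in the last entry. Therefore $M(y,r)\preceq M(y+W,r)+\Lambda(y,r)+O(L^{-2})$. Iterating gives
\[
M(y,r)\preceq Q(r)+o(1),\qquad Q(r):=\E\Cov(G|t,\ell(t)+2^{-r}G)+\sum_{y'}\Lambda(y',r).
\]
The function $r\mapsto I(t_{y+W};O(y,r)|t_y)$ is nondecreasing and at most $I(t_{y+W};\ell|t_y)$. By \eqref{mmse}, its derivative between integers is $\tr\Lambda(y,r)$. Summing in $y$,
\[
\int_a^b\tr Q\le H(\ell(t)_b|t)+I(t;\ell)+O(1)\le I(\ell;p)+O(1).
\]
Let $Q_i$ be the average of $Q$ over window $i$. Write $\theta=iW$ and $y=jW$. It remains to show that $\E\Pi_i\preceq M(y,r)+o(1)$ for most pairs, uniformly for $r$ with $R:=2^{\theta+y-r}\in[2^{5W},2^{7W}]$. We may assume that $\theta+y\le b-2k'$.

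\emph{Step 2: Two independence relations.} Put $z=\ell(t_y)$, $w=x-(t-t_y)v_\theta$, $V=v_{\theta+k'}$, and
\[
C=(t_y,v_\theta,z_{\theta+y-k}),\qquad C'=(t_y,v_\theta,w_{\theta+y-k}).
\]
Since $|z-w|\lesssim2^{-\theta-y}$, we have $\PP(C\ne C')\lesssim2^{-k}$. We claim that for all but $o((L/W)^2)$ pairs,
\begin{equation}\label{ind}
\begin{gathered}
I(t_{y+k};z_{\theta+y+k},V\,|\,C)\le L^{-1/2},\\
I(V;t_{y+k},w_{\theta+y+k}\,|\,C')\le L^{-1/2}.
\end{gathered}
\end{equation}
Fix $y$. The partitions $C$ refine as $\theta$ increases, and the one at $\theta+k'$ determines $(z_{\theta+y+k},V)$. By the chain rule, the first quantity has sum at most $k'H(t_{y+k}|t_y)\le kk'$ over $i$. Next fix $\theta$. The variable $C'$ at $y+k'$ determines $(C',t_{y+k},w_{\theta+y+k})$ at $y$, up to $O(1)$ choices that arise with probability $O(2^{2k-k'})$. So the second quantity has sum $\lesssim k'(H(V|v_\theta)+1)\lesssim k'^2$ over $j$. Markov's inequality gives \eqref{ind}.

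\emph{Step 3: Translation invariance.} Let $\tau=2^y(t_{y+k}-t_y)$ and $\nu=2^\theta(V-v_\theta)$. Then
\[
2^{\theta+y}w=2^{\theta+y}z+\tau\nu+O(2^{-k}).
\]
Let $\mu_V$ be the density of $2^{\theta+y}z+RG$ given $(C,V)$. Let $\lambda_\tau$ be the density of $2^{\theta+y}w+RG$ given $(C',\tau)$. By \eqref{ind} and Pinsker's inequality, each of them is close in $L^1$ to the corresponding density given both $V$ and $\tau$. Since $L^{-1/4}\le2^{-k}$,
\[
\E\|\mu_V(\cdot-\tau\nu)-\lambda_\tau\|_{L^1}\lesssim2^{-k}.
\]
By \eqref{ind}, this also holds when $V$ and $\tau$ are sampled independently given $C$. Sample $V,V',\tau,\tau'$ independently given $C$, and use the estimate four times. We get
\[
\E\|\mu_V(\cdot+u)-\mu_V\|_{L^1}\lesssim2^{-k},\qquad u=(\tau-\tau')(\nu-\nu').
\]
Let $\zeta=\E[G|C,V,z+2^{-r}G]=-R\nabla\log\mu_V$. The second derivatives of $\mu_V$ have $L^1$ norm $O(R^{-2})$. So, for fixed $C,V,u$,
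\begin{equation}\label{score}
\E|\zeta\cdot u|\le R\|\mu_V(\cdot+u)-\mu_V\|_{L^1}+O(|u|^2/R).
\end{equation}

\emph{Step 4: Conclusion.} Since $S$ is admissible, for most $j$ with $\beta_j\ge\e W$ the law of $t_{y+W}$ given $t_y$, $S$ and the original line has entropy at least $\e W/2$, with probability $1-o(1)$. By concavity, its law given $C$ has entropy at least $\e W/4$, with probability $1-o(1)$. For such $C$ we have $\PP(|\tau-\tau'|\ge2^{-W}\,|\,C)\gtrsim\e$. Restrict to these $C$. Then \eqref{score} gives $\E|\zeta\cdot(\nu-\nu')|\lesssim_\e2^{-5W}$. The same bound follows for $\nu'-\nu''$, where $\nu''$ is a further sample. Hence
\[
\E\big[\zeta^T\Cov(\nu|C)\zeta/|\zeta|\big]\lesssim_\e2^{-5W}.
\]
Let $\Pi_C$ project onto the eigenvectors of $\Cov(\nu|C)$ with eigenvalue at least $2^{-4W}$. As $\zeta$ has bounded moments, $\E|\Pi_C\zeta|^2=o(1)$. Also $\E[\zeta\zeta^T|C]\preceq\mathbf 1$, and $(C,V,z+2^{-r}G)$ determines $O(y,r)$. Thus
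\[
\mathbf 1-M(y,r)\preceq\E\zeta\zeta^T\preceq\mathbf 1-\E\Pi_C+o(1).
\]
Finally, $(p,v_\theta)$ determines $C'$, which equals $C$ outside probability $O(2^{-k})$. Comparing conditional variances gives $2^{-3W}\E\tr((\mathbf 1-\Pi_C)\Pi_i)\lesssim2^{-4W}$. So $\E\Pi_i\preceq\E\Pi_C+o(1)$, as required.
\end{proof}

If $y\in\Sigma$, then every neighborhood of $y$ of length comparable to $L$ contains $\gtrsim L/W$ levels $jW$ with $\beta_j\ge\e W$, for some $\e>0$. So there is $j$ with $jW=y+o(L)$ and
\begin{equation}\label{shift}
W\sum_i\E\tr\big(\E[\Pi_i|S]-Q_{i+j}\big)_+=o(L).
\end{equation}
By (a), the same holds with $P_i$ in place of $\E[\Pi_i|S]$.

\subsection{Two lemmas}

\begin{lemma}\label{mann}
Fix $\sigma>0$ and let $M\to\infty$. Let $F,U$ be subsets of an integer interval $J\subset[0,M]$. Let $B$ be a set of integers in $[0,M]$ with $|B\cap[0,m]|\ge\sigma m-o(M)$ for $m\le M$. Suppose that only $o(M^2)$ pairs $(f,j)\in F\times B$ have $f+j-6\in U$ or $f+j-7\in U$. Then $|F|+|U|\le|J|+o(M)$.

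If in addition $F$ has $\gtrsim M$ elements below $m_1$, and $U$ has $\gtrsim M$ elements above $m_2$, then
\[
|F|+|U|\le|J|-\sigma(m_2-m_1)+o(M).
\]
\end{lemma}

\begin{proof}
Green's removal lemma \cite{Gr} says that if $x+y=z$ has $o(M^2)$ solutions in three subsets of $[-M,M]$, then deleting $o(M)$ elements destroys all of them. So we may assume that there are no such pairs, and that $\min F\ge7$.

Fix $0<\sigma'<\sigma$, and let $j_0\in[0,M+1]$ minimize $|B\cap[0,j)|-\sigma'j$. Then $j_0=o(M)$, and $B'=B-j_0$ satisfies $|B'\cap[0,m)|\ge\sigma'm$ for $m\le M+1-j_0$. In particular $0\in B'$. With $F'=F+j_0-7$, the set $F'+B'+\{0,1\}$ misses $U$. So $F'$ and $U$ are disjoint, which is the first claim.

List the elements of $F'\cup U$ from $\min F'$ to $\max U$. Cut the list into blocks, each made of a nonempty run $F_0\subset F'$ followed by a nonempty run $U_0\subset U$. If a block spans $m$ integers, then $U_0-F_0-\{0,1\}\subset[0,m)\setminus B'$. The left side has at least $|U_0|+|F_0|$ elements, so $|U_0|+|F_0|\le(1-\sigma')m$. Sum over the blocks and let $\sigma'\to\sigma$.
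\end{proof}

\begin{lemma}\label{flag}
For every $\phi>0$ there is $c>0$ with the following property. Let $F$ be a random subspace of $\R^d$ whose projection satisfies $0.1\cdot\mathbf 1\preceq\E\Pi_F\preceq0.9\cdot\mathbf 1$. Then there is a matrix $A$, with $A$ and $A^{-1}$ bounded by $1/c$, such that each diagonal entry of $\Pi_{AF}$ exceeds $1-\phi$ with probability at least $c$, and is below $\phi$ with probability at least $c$.
\end{lemma}

\begin{proof}
The subspaces in the support $\mathcal F$ of the law span $\R^d$ and have trivial intersection. We claim that any such family admits a complete flag $V_0\subset\dots\subset V_d$ such that, for each $m$, the number $\dim(F\cap V_m)-\dim(F\cap V_{m-1})$ takes both values $0$ and $1$ on $\mathcal F$. If $\mathcal F=\{0,\R^d\}$, any flag works. Otherwise choose a proper nonzero $F_0\in\mathcal F$. The families $\{F\cap F_0\}$ in $F_0$ and $\{(F+F_0)/F_0\}$ in $\R^d/F_0$ both span and have trivial intersection. Concatenate the flags given by induction.

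In a basis adapted to the flag, take $A=\operatorname{diag}(K,K^2,\dots,K^d)$. As $K\to\infty$, $AF$ tends to the coordinate subspace given by those $m$ where the number above is $1$. So for large $K$ the required events are open sets meeting $\mathcal F$, and they have positive probability. Uniformity follows from weak compactness of the set of laws.
\end{proof}

\section{Ranges of scales with small gain}\label{small}

In this section $t$ has dimension at least $\sigma$ over a short range of levels $[0,Y]$. We show that on any range where the gain is much smaller than $Y$, the lines fill convex sets.

We use Bourgain's sum-product theorem \cite{Bo} in the following form, obtained by iterating \cite[Theorem 1]{He} for the algebra $\R$. Given $\sigma,\eta'>0$, there are $k$ and $\e_0>0$ such that the following holds for large $Y$. Suppose that $\Lambda\subset[-2^{\e_0Y},2^{\e_0Y}]$ meets at least $2^{\sigma r-\e_0Y}$ dyadic intervals of length $2^{-r}$, for each $r\le Y$. Then the set $\Lambda_k$ of signed sums of at most $k$ products of at most $k$ elements of $\Lambda$ meets at least $2^{(1-\eta')Y}$ dyadic intervals of length $2^{-Y}$. We also use the discretized Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke--Ruzsa calculus, as in \cite{Bo,He}.

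\begin{lemma}\label{local}
Given $\sigma,\eta>0$, there is $\e>0$ such that the following holds for large $Y$. Let $\ell=\ell_Y$ be a bounded random line, let $t=t_Y\in[0,1)$, and put $x=\ell(t)_Y$. Suppose that
\[
I(t;\ell)\le\e Y,\qquad2H(x|t)\le H(\ell)+\e Y,
\]
and that outside probability $\e$ we have $\PP(t_r|\ell)\le2^{\e Y-\sigma r}$ for all $r\le Y$. Then some function $z$ of $\ell$ localizes $\ell$ to an ellipsoid $K_z$, with $B(2^{-Y})\subset K_z\subset B(1)$ and
\[
H(z)\le\eta Y,\qquad H(\ell|z)\ge2\,\E\log(2^{dY}|K_z|)-\eta Y .
\]
\end{lemma}

\begin{proof}
Here $\lessapprox$ allows factors $2^{O(\sqrt\e Y)}$, with constants depending on $\sigma$ and $\eta$. Sizes of finite sets are covering numbers at scale $2^{-Y}$. Let $m$ and $\nu$ be the laws of $\ell$ and $t$. Draw copies $(t^i,x^i)$ of $(t,x)$, $i=1,2,3$, independently given $\ell$. Put
\[
u=-\log m(\ell),\qquad u_i=-\log\PP(x^i|t^i),\qquad k_i=\log\frac{\PP(t^i|\ell)}{\nu(t^i)} .
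\]
If $q$ has total mass $O(1)$, then the negative part of $\log(\PP/q)$ has bounded mean, so Markov's inequality applies to $\log(\PP/q)$. We use this for $k_i$. We also use it for $q(\ell,t^1,t^2)=\Delta^d\,\PP(t^1,x^1)\PP(t^2,x^2)$, where $\Delta=\max(|t^1-t^2|,2^{-Y})$. In that case
\[
\log(\PP/q)=u_1+u_2+k_1+k_2-u+d\log(1/\Delta)
\]
has mean $O(\e Y)$. Thus, outside probability $O(\sqrt\e)$, for all $i\ne j$ and $r\le Y$,
\[
2^{|k_i|}\lessapprox1,\quad|t^i-t^j|\gtrapprox1,\quad2^{u_i+u_j}\lessapprox2^u,\quad\PP(t^i_r)\lessapprox2^{-\sigma r}.
\]

Let $\mathcal L$ be any set of lines with $m(\mathcal L)\ge\eta/(8d)$. Intersect the event above with $\{\ell\in\mathcal L\}$, and pigeonhole the integer parts of $u$ and the $u_i$. The result has $m\times\nu^3$ measure $\gtrapprox1$. So we can fix $t^1,t^2$ such that, for a set of $t^3$ of $\nu$-measure $\gtrapprox1$, there are $\gtrapprox2^u$ lines of $\mathcal L$, each of mass $\sim2^{-u}$, with $x^i\in X_i$. Here $X_i$ depends only on $t^i$ and has $\lesssim2^{u_i}$ points. Since two points determine a line, $2^{u_i}\approx N:=2^{u/2}$.

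Now $\ell(t^3)$ is a multiple of $\ell(t^1)+\lambda\ell(t^2)$, where $\lambda=(t^3-t^1)/(t^2-t^3)$. For each $\lambda$, the Balog--Szemer\'edi--Gowers theorem gives $X_i^\lambda\subset X_i$ with $|X_1^\lambda+\lambda X_2^\lambda|\lessapprox N$, such that $X_1^\lambda\times X_2^\lambda$ contains $\gtrapprox N^2$ of our lines. By Cauchy--Schwarz there is $\lambda_0$ such that $|X_i^\lambda\cap X_i^{\lambda_0}|\gtrapprox N$ for $i=1,2$ and a set of $t^3$ of measure $\gtrapprox1$. Let $X=X_2^{\lambda_0}$, and let $\Lambda$ be the corresponding set of ratios $\lambda/\lambda_0$. Ruzsa calculus gives $|X+\lambda X|\lessapprox N$, first for $\lambda\in\Lambda$ and then for $\lambda\in\Lambda_k$. The sum-product theorem applies to $\Lambda$; we take $\eta'=\eta/(4d)$.

For $\lambda\in\Lambda_k$, the set $\lambda X$ is covered by $\lessapprox1$ translates of $X-X$. So $\lambda(x-x')\in2X-2X+O(2^{-Y})$ for $\gtrapprox N^2$ pairs in $X^2$, where $2X=X+X$. By averaging, there are $x'$ and a set $X'\subset X$ of size $\gtrapprox N$ such that, for each $x\in X'$, this holds for a set of $\lambda$ of Lebesgue measure $\gtrapprox2^{-\eta'Y}$.

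Choose $e_1,\dots,e_d\in(X'-x')\cup B(2^{-Y})$ with maximal $|\det|$. Then $K=\sum_i[-1,1]e_i$ contains $X'-x'$ and $B(2^{-Y})$. The $O(2^{-Y})$-neighborhood of $2dX-2dX$ contains a set of points $\sum\lambda_ie_i$ of volume $\gtrapprox2^{-d\eta'Y}|K|$. Hence $2^{dY}|K|\lessapprox2^{d\eta'Y}N$. Both $X$ and $X_1^{\lambda_0}$ are covered by $\lessapprox1$ translates of $K$. So $\gtrapprox N^2$ lines of $\mathcal L$, of comparable masses and total mass $\gtrapprox1$, are localized to $K$.

Remove these lines and repeat until the remaining mass is below $\eta/(8d)$. There are $\lessapprox1$ steps. Let $z$ be the step at which $\ell$ is removed, and use $K_z=B(1)$ for the remainder.
\end{proof}

The next proposition does not use (C1), and it applies to segment configurations. In it, $Y$, $a$ and $b$ are fixed multiples of $L$.

\begin{prop}\label{fill}
Given $\sigma,\phi>0$, there is $\e>0$ with the following property. Suppose that $\beta(u)\ge\sigma u$ for $uL\le Y$, that $w=b-a\ge Y>0$, and that
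\[
\gamma[a,b+Y]\le\e Y,\qquad I(t_Y;\ell_{b+Y}|\ell_a)\le\e Y .
\]
Then some $S$ containing $\ell_a$ localizes $\ell$ to an ellipsoid $\Om$, with $B(2^{-b})\subset\Om\subset B(2^{-a})$ and
\[
H(S|\ell_a)\le d\phi w,\qquad H(\ell_b|S)\ge2\,\E\log(2^{db}|\Om|)-\phi w .
\]
\end{prop}

\begin{proof}
Choose $\eta_1$, then $\eta$, then $\e$ sufficiently small. Start with $S=\ell_a$ and $\Om=B(2^{-a})$. We will maintain
\begin{equation}\label{inv}
\begin{gathered}
H(S|\ell_{b+Y})=o(L),\qquad\gamma(\ell_{b+Y}|S)\le\e Y+o(L),\\
H(S|\ell_a)\le\phi\,\E\log\big(|B(2^{-a})|/|\Om|\big).
\end{gathered}
\end{equation}
In particular $S$ is admissible, and $I(t_Y;\ell_{b+Y}|S)\le\e Y+o(L)$.

Given $S$, subtract a fixed line and normalize $\Om$ to the unit ball. Let $\Om_b$ be the image of $B(2^{-b})$. In these coordinates put $x=\ell(t_Y)_Y$, which $p$ determines up to $O(1)$ bits. By Lemma \ref{two} and its proof,
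\begin{equation}\label{half}
H(x|S,t_Y)=\tfrac12H(\ell_Y|S)+O(\e Y).
\end{equation}
The lower bound here comes from $I(\ell_Y;t_Y,x)\ge\frac12H(\ell_Y)-o(L)$, which holds for most individual values of $S$. So by Markov's inequality and \eqref{frost}, Lemma \ref{local} applies outside a set of values of $S$ of probability $O(\sqrt\e)$. Take $K_z=B(1)$ on that set. We obtain $z$ and $K_z$ satisfying the conclusions of Lemma \ref{local} conditionally on $S$. Put $K_z^+=K_z+\Om_b$.

\emph{Case 1: $\E\log(1/|K_z^+|)>\eta_1Y$.} We shrink $\Om$. The point is to do so without increasing the gain. Let $z'$ be a copy of $z$ sampled given $(S,p)$. Given $(S,t_Y,z,z')$, the point $x$ lies in a translate of $O(1)(K_z\cap K_{z'})$. Since $H(z,z'|S)\le2\eta Y$, \eqref{half} gives
\[
\E\log\big(|K_z|/|K_z\cap K_{z'}|\big)\lesssim\eta Y .
\]
So outside probability $O(\sqrt\eta)$, each of $K_z^+,K_{z'}^+$ lies in the $2^{\sqrt\eta Y}$-dilate of the other.

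Put $R=\eta_1Y/(20d^2)$. List the semiaxes of $K_z^+$ in decreasing order, preceded by $1$. With probability $\gtrsim\eta_1$, two consecutive terms have ratio at least $2^{8R}$. Let $U$ be the span of the $m$ axes after such a gap, and let $U'$ be the span of the $m$ shortest axes of $K_{z'}^+$. When the two ellipsoids are comparable as above, $U$ and $U'$ make an angle at most $2^{-6R}$. Fix a suitable translate of the grid of side $2^{-2R}$ in the space of projection matrices. Then $U$ and $U'$ are defined and lie in the same cell, on an event $\mathcal E$ of probability $\gtrsim\eta_1$. Let $Z$ record $m$ and this cell on $\mathcal E$, and let $Z=0$ elsewhere.

Either of $z$ and $z'$ determines $Z$ up to $O(1)$ bits. Since $z'$ is independent of $\ell$ given $(S,p)$, we have $I(Z;\ell|S,p)=O(1)$. So adding $Z$ to $S$ increases the gain in \eqref{inv} by at most $O(1)$. On $\mathcal E$, compress $\Om$ by $2^{-R}$ along a fixed subspace in the cell. Elsewhere, leave $\Om$ unchanged. The new ellipsoid $\Om'$ contains a fixed multiple of $K_z^+$, so we may assume that $\Om'\supset\Om_b$.

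Replace $S$ by $(S,Z,\ell_{\Om'})$. This adds at most $\eta Y+O(1)$ to the entropy, while $\E\log(1/|\Om|)$ increases by $\gtrsim\eta_1^2Y$. Together with Lemma \ref{two}, this preserves \eqref{inv}. Case 1 can occur only $O(w/(\eta_1^2Y))$ times, a bound independent of $L$.

\emph{Case 2: $\E\log(1/|K_z^+|)\le\eta_1Y$.} Let $\Om_1$ be any ellipsoid determined by $S$ with $2^{-Y}\Om+\Om_b\subset\Om_1\subset\Om$. Then $H(\ell_Y|S,z,\ell_{\Om_1})\le2\E\log(2^{dY}|K_z\cap\Om_1|)+O(1)$. Using $|K_z\cap\Om_1||K_z+\Om_1|\sim|K_z||\Om_1|$, we get
\begin{equation}\label{topfull}
H(\ell_{\Om_1}|S)\ge2\,\E\log(|\Om|/|\Om_1|)-3\eta_1Y .
\end{equation}
Return to the original coordinates. Choose $y\in\Sigma\cap[\sigma Y,Y]$, and put $\Om^r=\Om\cap B(2^{-r})$ for $r\le b$. Apply \eqref{drop} with $\Om'=\Om^r$. Here $\Om_2=\Om^{r-y}$ and $|\Om|/|\Om_1|\sim|\Om^{r-y}|/|\Om^r|$. So \eqref{inv} and \eqref{topfull} give
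\[
H(\ell_{\Om^r}|\ell_{\Om^{r-y}},S)\ge2\,\E\log(|\Om^{r-y}|/|\Om^r|)-4\eta_1Y .
\]
Sum over $r=b,b-y,\dots$ with $r>a$. The total error is $O(\eta_1w/\sigma)\le\phi w$.
\end{proof}

\section{Proof of Proposition \ref{gain}}\label{proof}

Suppose that the proposition fails. Then there are $\eta>0$ and $\alpha$-configurations, with $\alpha\to0$, such that $\gamma\le(1-\eta)d\alpha L$. We always let $L\to\infty$ first and $\alpha\to0$ second. We write $X\ll X'$, or $X=o_\alpha(X')$, if $X/X'\to0$ in this iterated limit. Fix a small $\phi>0$, depending on $\eta$ and $d$. There are two cases.

\emph{Case 1:} For every $N$ there are arbitrarily small $\alpha$ for which $\Sigma\cap[0,L/N]$ contains $N$ points that are $N\alpha L$-separated.

\emph{Case 2:} For some $N$ and all small $\alpha$, the set $\Sigma\cap[0,L/N]$ is covered by $N$ intervals of length $2N\alpha L$.

\subsection{Case 1}
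Let $y$ be the largest of the $N$ points, and let $y'$ be the smallest gap between them. Along a subsequence, $\alpha L\ll y'\ll y\ll L$. Subtracting two instances of \eqref{flat} gives $h[r,r+y']=dy'+O(\alpha L)$ for $r\le L-y$. So if $N_1\to\infty$ slowly enough as $\alpha\to0$, then $N_1y\ll L$ and
\begin{equation}\label{tight}
h[0,r]=dr+o_\alpha(y)\qquad(r\le2(N_1+1)y).
\end{equation}
By the chain rule, we can choose $\theta_0\in\{2y,4y,\dots,2N_1y\}$ and $\theta_1=\theta_0+2y$ with
\begin{equation}\label{dep}
I(t_{2y};\ell_{\theta_1}|\ell_{\theta_0})\le2y/N_1\ll y .
\end{equation}
Let $J_0=[\theta_0,\theta_0+y]$. A bar denotes the average over $r\in J_0$.

\subsubsection{Choice of coordinates}
Let $t',t''$ be copies of $t_{2y}$, independent of each other and of $(\ell,t)$ given $\ell_{\theta_1}$. Put $X=(\ell_{\theta_1}(t'),\ell_{\theta_1}(t''))$. Let $\mu$ be the image, under evaluation at $t'$ and $t''$, of the law of $\ell_{\theta_1}$ given $\ell_{\theta_0}$ alone. For a matrix $A$ with singular values $2^{-c_i}$, let $g_{r,A}$ be the law of $2^{-r}(AG_1,AG_2)$, where $G_1,G_2$ are independent standard Gaussians. With ${\rm D}$ denoting relative entropy, define
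\[
f(A)=\overline{{\rm D}\big(g_{r,A}(\cdot-X)\,\|\,\mu*g_{r,A}\big)},\qquad\Psi(A)=f(A)-\sum_ic_i+\tfrac12\sum_i|c_i| .
\]
For a parameter $R\ll y$, let $A$ minimize $\Psi$ over a net of relative precision $2^{-R}$ in $\{\max|c_i|\le R\}$ that contains $\mathbf 1$. Then $A$ is random, $H(A)=O(R)$, and $A$ is independent of $(\ell,t)$ given $\ell_{\theta_1}$.

Test the relative entropy on the event that both coordinates lie within $2^{-r}A\,B(L)$ of those of $X$. By (C1) and \eqref{sep}, with probability $1-o(1)$,
\[
f(A)\ge\psi+\sum_ic_i-o(L),\qquad\psi:=d(\theta_0+y/2)+\log\PP(\ell_{\theta_0}).
\]
On the other hand, \eqref{tight} and \eqref{dep} give $\E f(\mathbf 1)\le\overline{h[\theta_0,r]}+o_\alpha(y)\le\E\psi+o_\alpha(y)$. Since $\Psi(A)\le f(\mathbf 1)$, we get $\E\sum|c_i|\le R_0$ for some $R_0\ll y$ independent of $R$. Choose $R_0\ll R\ll y$. Then $\max|c_i|\le R/2$ with probability $1-o_\alpha(1)$.

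From now on we use the coordinates $A^{-1}x$ on $\R^d$. The symbols $h$, $\ell_{\theta_0}$ and $\ell_{\theta_1}$ keep their old meaning.

\subsubsection{Periodicity}
Apply Proposition \ref{sum} on $[\theta_0-R,L-R]$ with $S=(\ell_{\theta_0},A)$. Changing coordinates and conditioning on $A$ change entropies by $O(R)$. So the gain on this range is $o_\alpha(y)$. By \eqref{trP}, for every subinterval $J$,
\begin{equation}\label{trJ}
\E\int_J\tr P=\tfrac12h(J)+o_\alpha(y).
\end{equation}
By \eqref{shift} at the level $0\in\Sigma$, we have $W\sum\E\dim F_i\le W\sum\E\tr P_i+o_\alpha(y)$.

Round each $F_i$ to a subspace $\hat F_i$ in a $1/W$-net, with projection $\hat\Pi_i$. The whole sequence $(\hat F_i)$ has entropy $O(L\log W/W)=o(L)$. Add it to $S$, and redefine $P$ and $Q$ for the enlarged $S$. Then \eqref{trJ} still holds. Proposition \ref{sum}(a) gives $P_i\preceq\hat\Pi_i+o(1)$, so comparing traces,
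\begin{equation}\label{proj}
W\sum_i\E\|P_i-\hat\Pi_i\|=o_\alpha(y).
\end{equation}

Now use \eqref{shift} with $j_0W=o(L)$ and with $j_1W=y+o(L)$, and put $j=j_1-j_0$. The first instance and the trace bounds give $W\sum\E\|Q_{i+j_0}-P_i\|=o_\alpha(y)$. The second then gives $W\sum\E\tr(P_i-P_{i+j})_+=o_\alpha(y)$. The sum $W\sum\E\tr(P_i-P_{i+j})$ telescopes to the difference of two integrals over intervals of length $y+o(L)$. It is $o_\alpha(y)$ by \eqref{trJ} and \eqref{flat}. Hence
\begin{equation}\label{per}
W\sum_i\E\|\hat\Pi_i-\hat\Pi_{i+j}\|=o_\alpha(y).
\end{equation}
The sum runs over the entire range of levels. So the pattern of subspaces on $J_0$ is repeated, with relative error $o_\alpha(1)$, on each translate of $J_0$ by a multiple of $jW$.

\subsubsection{The pattern is balanced}
We claim that, with probability $1-o_\alpha(1)$,
\begin{equation}\label{bal}
\text{the average of $\hat\Pi_i$ over $J_0$ has all its eigenvalues in $[0.1,0.9]$.}
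\end{equation}
Let $S'=(S,t',t'')$. Let $M_1(r),M_2(r)$ be the two diagonal $d\times d$ blocks of
\[
\E\big[\Cov(G|S',X+2^{-r}G)\,\big|\,S\big].
\]
We first show that $\overline{M_1}$ and $\overline{M_2}$ are within $o_\alpha(1)$ of $\overline P$ in mean. Let $M_1'\succeq M_1$ be the matrix obtained when only the first component of $X+2^{-r}G$ is observed. Define $M_2'$ likewise. By \eqref{mmse}, \eqref{sep}, \eqref{tight} and \eqref{dep},
\[
\E\tr(\overline{M_1}+\overline{M_2})\ge d-o_\alpha(1).
\]
Given $\ell_{\theta_0}$, the point $p$ determines $\ell(t_{2y})$ down to level $\theta_1$. So
\[
y\,\E\tr\overline{M_1'}\le\tfrac12\big(h(J_0)+\gamma\big)+o_\alpha(y)=\tfrac12dy+o_\alpha(y).
\]
Revealing $p$ decreases $M_1'$. Once $p$ is known, observing $\ell(t')$ at level $r$ amounts to observing $v$ at level $r+\log|t-t'|=r-o(L)$. The extra conditioning on $t',t''$ decreases $\E\int_{J_0}\tr P$ by at most $I(t',t'';\ell|S,p)$, which is $o_\alpha(y)$ by \eqref{dep}. Thus $\overline{M_1'}\succeq\overline P-o_\alpha(1)$. The same statements hold for $M_2'$. Since $\E\tr\overline P=d/2+o_\alpha(1)$, all these matrix inequalities are equalities up to $o_\alpha(1)$.

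Next we use the minimality of $A$. Let $\lambda=1.1$, and let $e$ be a unit vector determined by $S$. Let $T$ compress the direction $e$ by $\lambda^{-1}$. Replacing $A$ by $AT$ does not decrease any $c_i$, and increases their sum by $\log\lambda$. The reverse holds for $AT^{-1}$. So when $\max|c_i|\le R/2$,
\begin{equation}\label{opt}
\begin{gathered}
f(AT)-f(A)\ge\tfrac12\log\lambda-o(1),\\
f(A)-f(AT^{-1})\le\tfrac32\log\lambda+o(1).
\end{gathered}
\end{equation}
Given $S'$, the mean of $f$ is the average over $J_0$ of two terms. The first is the mutual information between $X$ and its noisy version. The second is ${\rm D}(\mu'*g_{r,A}\|\mu*g_{r,A})$, where $\mu'$ is the law of $X$ given $S'$.

The second term decreases as the noise grows, and its mean is at most $I(S';\ell_{\theta_1}|\ell_{\theta_0})=o_\alpha(y)$. Compare $T^{\pm1}$ with a shift of $r$ by $\pm\log\lambda$. After averaging over $J_0$, we see that this term contributes $o_\alpha(1)$ in mean to \eqref{opt}.

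For the first term, put $m_e=\langle(\overline{M_1}+\overline{M_2})e,e\rangle$. Mean square errors decrease when the noise decreases, and Fisher information decreases when the noise increases. So by \eqref{mmse}, the first term contributes at most $\lambda^2m_e\log\lambda$ to the first difference in \eqref{opt}. It contributes at least $(2-\lambda^2(2-m_e))\log\lambda$ to the second. Hence $0.4\le m_e\le1.6$ with probability $1-o_\alpha(1)$. Taking for $e$ the extreme eigenvectors of $\overline P$, and using \eqref{proj}, we obtain \eqref{bal}.

\subsubsection{Counting the gain}
When \eqref{bal} holds, apply Lemma \ref{flag} to a uniformly chosen $\hat F_i$ from $J_0$, and make the resulting bounded change of coordinates. Consider the range $[\theta_1+2R,L-2R]$. Add to $S$ the variable $\ell_{\theta_1}$ and the cell of $\ell$ at the first level of this range. Apply Proposition \ref{sum} once more, and call the resulting matrices $P_i'$ and $Q_i'$.

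Given $\ell_{\theta_1}$, the matrix $A$ is independent of $(\ell,t)$, so conditioning on $A$ does not change $\gamma[\theta_1,L]$. The subspaces $\hat F_i$ cost $o(L)$ bits. By Lemma \ref{two}, we therefore have
\begin{equation}\label{total}
W\sum_i\E\tr(Q_i'-P_i')\le\gamma+o(L),
\end{equation}
with no error term $O(R)$.

As in \eqref{proj}, $P_i'$ agrees with the projection onto $\hat F_i$ in the new coordinates, up to a total error $o_\alpha(y)$. By \eqref{shift} and \eqref{total}, so does $Q'_{i+j_0'}$ for some $j_0'=o(L/W)$. Apply \eqref{per} to $J_0+3jW$ and to the last translate of $J_0$ in the range. With probability $1-o_\alpha(1)$, the following then holds for every $m\le d$:
\begin{itemize}
\item $P_i'(m,m)>1-2\phi$ for $\gtrsim_\phi y/W$ windows below level $\theta_0+5y$;
\item $Q_i'(m,m)<2\phi$ for $\gtrsim_\phi y/W$ windows above level $L-3y$.
\end{itemize}

Fix $0<\e<\min(\alpha,\phi)$. For $0<s<1$ and each $m$, put
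\begin{gather*}
F=\{i:P_i'(m,m)>s\},\qquad U=\{i:Q_i'(m,m)\le s-\e\},\\
B=\{j:\beta_j\ge\e W\}.
\end{gather*}
By (C2) and Proposition \ref{sum}, Lemma \ref{mann} applies with $M=L/W$ and $\sigma=\alpha-\e$, with probability $1-o(1)$. Its first part gives $|U^c|-|F|\ge-o(M)$, where the complement is taken in the range. Now suppose that $3\phi<s<1-2\phi$ and the two properties above hold. Since $y/L$ is fixed as $L\to\infty$, the second part applies and gives
\[
|U^c|-|F|\ge(\alpha-\e)(L-\theta_0-8y)/W-o(M).
\]
Integrate in $s$, sum over $m$, take expectations, and let $\e\to0$. By \eqref{total},
\[
\gamma\ge\big(1-5\phi-o_\alpha(1)\big)d\alpha L .
\]
This is a contradiction when $\phi$ is small.

\subsection{Case 2}
Along a subsequence, the sets $\Sigma/L$ converge in the Hausdorff metric to a set $\Sigma_\infty$, and $\Sigma_\infty\cap[0,1/N)$ is finite. Let $\rho$ be the least positive element of $\Sigma_\infty\cup\{1\}$, and let $y=\max(\Sigma\cap[0,\rho L/2])$. Then $y\ll L$. Since $\beta$ is constant from $y/L$ to $\rho-o_\alpha(1)$,
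\begin{equation}\label{ybig}
y\ge\beta(y/L)L\ge(1-o_\alpha(1))\alpha\rho L .
\end{equation}

One of the $N$ covering intervals, cut off at $y$, carries $d\beta$-mass at least $\alpha\rho/(2N)$. Let $\sigma=\rho/(8N^2)$, and let $y_0$ minimize $\beta(r/L)L-\sigma r$ on that interval. Then
\[
\beta(y_0/L+u)-\beta(y_0/L)\ge\sigma u\qquad\text{for }0\le uL\le Y:=\alpha\rho L/(4N).
\]
So Proposition \ref{fill} is available for the segment configuration at $y_0$, with $\sigma$ independent of $\alpha$.

Put $e(r)=h[0,r]-dr$. This function is $d$-Lipschitz. By \eqref{flat}, it is $o_\alpha(L)$ at the multiples of $\rho L$ and at $L$. These levels cut $[0,L]$ into $\lceil1/\rho\rceil$ pieces. We claim that each piece $[r_0,r_1]$ satisfies
\begin{equation}\label{piece}
\gamma[r_0,r_1]\ge\big(1-O(\phi)-o_\alpha(1)\big)dy .
\end{equation}

Suppose first that the segment configuration satisfies the hypotheses of Proposition \ref{fill} on an interval $[a,b]$ whose length $w$ is a multiple of $L$ independent of $\alpha$. Put $\omega=\E\log(2^{db}|\Om|)$. By \eqref{seg} and \eqref{wolff}, up to errors $o_\alpha(L)$,
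\[
h[a,b]=2\omega+O(\phi w),\qquad h[0,a]\ge db-\omega-O(\phi w).
\]
Eliminating $\omega$ gives, up to the same errors,
\begin{equation}\label{both}
2dw-2e(a)-O(\phi w)\le h[a,b]\le2e(b)+O(\phi w).
\end{equation}

Let $w_k=\phi^k(r_1-r_0)$ for $1\le k\le K$, and consider the intervals $[r_0+\phi w_k,r_0+w_k]$. For small $\alpha$ they have overlap at most two, even after being extended by $Y$. In the segment configuration, their gains sum to at most $2\gamma+o(L)\lesssim_{N,\rho}Y$. Their conditional informations with $t^*_Y$ sum to at most $2Y$. So if $K$ is large, independently of $\alpha$, one of them satisfies the hypotheses of Proposition \ref{fill}. On that interval $e(a)=O(\phi w)$, so \eqref{both} gives $h[a,b]\ge(2d-O(\phi))w$. In the same way, one of the intervals $[r_1-w_k,r_1-\phi w_k]$ has $e(b)=O(\phi w)$, and hence $h[a,b]=O(\phi w)$.

Since $y\ll L$, averaging gives levels $r<r'$ in the piece with
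\[
h[r,r+y]\ge(2d-O(\phi))y,\qquad h[r',r'+y]=O(\phi y).
\]
Applying \eqref{drop} between the levels $r$ and $r'+y$ proves \eqref{piece}. Summing over the pieces and using \eqref{ybig}, we obtain
\[
\gamma\ge\big(1-O(\phi)-o_\alpha(1)\big)d\alpha L ,
\]
where the constant in $O(\phi)$ depends only on $d$. This is again a contradiction. Proposition \ref{gain} follows, and with it Theorems \ref{main} and \ref{tubes}. \qed

\end{document}
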